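\documentclass[10pt]{amsart}
\usepackage{amsthm,amssymb,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\LL}{\mathbb L}
\newcommand{\Sm}{\mathbb S}
\newcommand{\dL}{\deg_{\mathbb L}}

\title[Large vertices in graphs avoiding a tree]{Large vertices in graphs avoiding a tree and the approximate skew Loebl--Koml\'os--S\'os conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $T$ be a tree with $k$ edges whose smaller colour class has $t$ vertices. We prove that, for large $k$, in every $n$-vertex graph without a copy of $T$ the vertices of degree at least $(1+\varepsilon)k$ have total degree at most $(1+\varepsilon)(t-1)n$. This is asymptotically best possible for every individual tree.

The inequality contains the approximate Loebl--Koml\'os--S\'os theorem and extends it from the median degree to all higher quantiles. It also gives the approximate form of the skew conjecture of Klimo\v sov\'a, Piguet and Rozho\v n, for all trees and all host graphs. The proof is self-contained and uses no regular pairs.
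\end{abstract}
\maketitle

\section{Introduction}
Minimum degree $k$ forces every tree with $k$ edges, and much of the extremal theory of trees asks how far this hypothesis can be weakened. The Erd\H os--S\'os conjecture, which replaces the minimum by the average, was proved in 2026 by GPT-6 Astra; see~\cite{RS,Woo}. The other classical weakening is due to Loebl, Koml\'os and S\'os~\cite{EFLS}.

\begin{conjecture}\label{conj:LKS}
If at least half of the vertices of a graph have degree at least $k$, then the graph contains every tree with $k$ edges.
\end{conjecture}

For large dense host graphs, Conjecture~\ref{conj:LKS} was proved approximately in~\cite{AKS,PS} and exactly in~\cite{Zha,Coo,HP}. For arbitrary host graphs, Hladk\'y, Koml\'os, Piguet, Simonovits, Stein and Szemer\'edi showed that $(1+\varepsilon)n/2$ vertices of degree at least $(1+\varepsilon)k$ suffice when $k$ is large. Their proof occupies four papers~\cite{HKP} and rests on a sparse extension of the regularity lemma. In the overview~\cite{HPS}, which is our starting point, the authors ask for an approach that needs neither this decomposition nor regular pairs.

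The fraction one half is needed only for trees with nearly equal colour classes. Klimo\v sov\'a, Piguet and Rozho\v n~\cite{KPR} proposed the following strengthening, and proved it approximately for dense host graphs.

\begin{conjecture}\label{conj:skew}
Let $0<r\le 1/2$. An $n$-vertex graph with more than $rn$ vertices of degree at least $k$ contains every tree with $k$ edges whose smaller colour class has at most $r(k+1)$ vertices.
\end{conjecture}

Both conjectures count the vertices of large degree. Our main result shows that their total degree is what matters.

\begin{theorem}\label{thm:main}
For every $\varepsilon>0$ there is $k_0$ with the following property. Let $T$ be a tree with $k>k_0$ edges whose smaller colour class has $t$ vertices. If an $n$-vertex graph does not contain $T$, then
$$\sum_{v:\ \deg(v)\ge(1+\varepsilon)k}\deg(v)\le(1+\varepsilon)(t-1)n.$$
\end{theorem}

The graph $K_{t-1,n-t+1}$ does not contain $T$, and for large $n$ its sum equals $(t-1)(n-t+1)$. So the coefficient $t-1$ is the right one for every tree. The degree threshold cannot be lowered below $k$, as disjoint copies of $K_k$ show. To our knowledge the inequality is new even for dense graphs. Applying it with $\varepsilon/2$ gives the following.

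\begin{corollary}\label{cor}
For every $\varepsilon>0$ there is $k_0$ such that for all $k>k_0$ and $0<\alpha\le r\le1/2$, every $n$-vertex graph with at least $\alpha n$ vertices of degree at least $(1+\varepsilon)rk/\alpha$ contains every tree with $k$ edges whose smaller colour class has at most $r(k+1)$ vertices.
\end{corollary}

The case $\alpha=r=1/2$ contains the theorem of~\cite{HKP}. The case $\alpha=r$ is the approximate form of Conjecture~\ref{conj:skew}, with $k_0$ independent of $r$. For fixed $\alpha$ and $r$ the degree bound is asymptotically sharp. Indeed, put $t=\lfloor r(k+1)\rfloor$ and join $K_{t-1}$ to an independent set so that the total order is $\lfloor(t-1)/\alpha\rfloor$. This graph contains no tree with a matching of size $t$.

We shall prove the following additive version.

\begin{theorem}\label{thm:add}
Theorem~\ref{thm:main} holds with the right-hand side replaced by $(t+\varepsilon k)n$.
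\end{theorem}

\begin{proof}[Deduction of Theorem~\ref{thm:main}]
Assume $\varepsilon\le1$. If $t\ge\varepsilon k/8$, apply Theorem~\ref{thm:add} with $\varepsilon^2/16$. Otherwise let $L$ be the set of vertices of degree at least $k$, and let $\Sigma$ be their total degree. Delete from $T$ the leaves in its larger class. At most $t-1$ vertices of that class remain. A copy of the remaining tree with the class of size $t$ inside $L$ would extend greedily to $T$. Hence $L$ spans at most $2t|L|$ edges, and the bipartite graph between $L$ and its complement is $(t-1)$-degenerate. Thus $\Sigma\le4t|L|+(t-1)n\le\varepsilon\Sigma/2+(t-1)n$.
\end{proof}

We cut $T$ at boundedly many \emph{hubs} into small pieces. A discharging argument (Section~\ref{sec:hubs}) finds many places for the hubs. It replaces the matching structures of~\cite{PS,KPR} by conditions on degrees alone. Such conditions survive a random embedding process (Section~\ref{sec:embed}), and this is why regular pairs are not needed.

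Several ingredients come from earlier work. Cutting the tree in this way goes back to~\cite{AKS}. The gap in the degree sequence comes from the sparse decomposition, conceived by Ajtai, Koml\'os, Simonovits and Szemer\'edi; see~\cite{HPS}. The dichotomy between small and expanding components in Section~\ref{sec:dec} is close in spirit to that decomposition and to Pokrovskiy's hyperstability theorem~\cite{Pok}, which is used in~\cite{DPRS} to transfer dense results to sparse graphs for trees of bounded degree. Our exponential prices are those of the multiplicative weights method~\cite{PST}.

We use two probabilistic facts~\cite{AS}. By Azuma's inequality, a martingale with $j$ differences bounded by $C$ deviates by $a$ or more with probability at most $2\exp(-a^2/(2jC^2))$. By the local lemma, events of probability at most $p$, each mutually independent of all but $D$ others, can all be avoided if $ep(D+1)\le1$.

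\section{Preparing the graph and the tree}
Fix $0<\varepsilon\le1$ and put $\rho=\varepsilon/20$. We write $a\gg b$ if $b$ is sufficiently small in terms of $a$ and the earlier constants. Choose $\rho\gg\zeta\gg\eta$. For each $\Omega\ge1/\eta$ choose further constants
$$\frac1\Omega\gg\delta\gg\mu\gg\frac1{M_0}\gg\frac1M\gg\frac1{\Omega'}\gg\kappa\gg\beta\gg\gamma\gg\frac1\lambda\gg\frac1N\gg\tau,$$
where $M$ and $N$ are integers, and put $\ell=\lceil4\Omega M/\mu\rceil+4$. Only boundedly many values of $\Omega$ will occur, and $k$ is large in terms of all the resulting constants.

Let $A$ and $B$ be the colour classes of $T$, with $|A|=t\le|B|$. Suppose that an $n$-vertex graph $G_0$ is a counterexample to Theorem~\ref{thm:add}.

\begin{lemma}\label{lem:gap}
For one of boundedly many values of $\Omega$, there are a subgraph $G\subseteq G_0$ and an independent set $\Psi$ of $G$ with $|\Psi|\le2n/\Omega'$ such that
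\begin{enumerate}[(a)]
\item all vertices outside $\Psi$ have degree at most $\Omega k$,
\item $G-\Psi$ has minimum degree at least $2\eta k$,
\item the set $\LL$ of vertices of degree at least $(1+\varepsilon/2)k$ in $G$ has total degree at least $t|V(G)|+\varepsilon kn/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
As $G_0$ does not contain $T$, any $j$ of its vertices span at most $kj$ edges. Let $\Omega_1=1/\eta$, and let $\Omega_{i+1}$ be the constant $\Omega'$ belonging to $\Omega_i$. For some $i\le\lceil2/\eta\rceil$, the vertices with degree in $(\Omega_ik,\Omega_{i+1}k]$ have total degree at most $\eta kn$. Put $\Omega=\Omega_i$, and let $\Psi$ consist of the vertices of degree above $\Omega'k$.

Delete the edges at vertices with degree in this interval, and the edges inside $\Psi$. In the graph induced outside $\Psi$, repeatedly isolate a vertex of degree below $2\eta k$, and let $Z$ be the set of vertices isolated there. They keep their edges to $\Psi$. We have deleted at most $4\eta kn$ edges. A vertex whose degree falls from at least $(1+\varepsilon)k$ to below $(1+\varepsilon/2)k$ loses at least an $\varepsilon/4$ fraction of its edges. So the vertices of degree at least $(1+\varepsilon/2)k$ still have total degree at least $(t+\varepsilon k)n-32\eta kn/\varepsilon$.

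Every $Z'\subseteq Z$ satisfies $e(Z',\Psi)\le t|Z'|+k|\Psi|$. Otherwise a subgraph would have degrees above $t$ in $Z'$ and above $k$ in $\Psi$, and $T$ would embed greedily with $A$ in $\Psi$. In particular, the vertices of $Z$ of degree at least $(1+\varepsilon/2)k\ge2t$ have total degree at most $2k|\Psi|$. Now delete $Z$. Allowing another $2k|\Psi|$ for vertices of $\Psi$ that fall below the threshold, our sum decreases by at most $t|Z|+5k|\Psi|$. This gives (c).
\end{proof}

From now on we work in $G$. We write $\Sm=V(G)\setminus\LL$, and $\dL(v)$ for the number of neighbours of $v$ in $\LL$.

\begin{lemma}\label{lem:tree}
There is a non-empty set $W\subseteq V(T)$, of size bounded in terms of $\tau,\beta,\ell$, with the following properties.
\begin{enumerate}[(a)]
\item Each component of $T-W$ has at most $\tau k$ vertices and at most two neighbours in $W$.
\item If it has two, we call it a \emph{link}, and the path between these neighbours has at least $2\ell+2$ inner vertices. Cutting this path after the $\ell$th inner vertex from either side splits the link into two \emph{ends} and a \emph{middle}.
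\item The ends of all links together have at most $\beta k$ vertices.
\end{enumerate}
\end{lemma}
\begin{proof}
Root $T$. Repeatedly take a lowest vertex whose remaining subtree has more than $\tau k$ vertices, put it in $W$, and remove that subtree. Add the root to $W$, and then all branch vertices of the smallest subtree containing $W$. Now (a) holds, $|W|=O(1/\tau)$, and there are fewer than $|W|$ links.

Let $j=\lceil4/\beta\rceil$. If the path through a link $F$ has fewer than $2\ell j+2$ inner vertices, add them all to $W$. Otherwise split its first $\ell j$ inner vertices into $j$ intervals of length $\ell$. One interval, together with the branches hanging from it, has at most $|F|/j$ vertices. Add to $W$ the path vertices preceding this interval, and do the same from the other side.
\end{proof}

The vertices of $W$ are the \emph{hubs}. A component of $T-W$ with a single neighbour in $W$ is an \emph{$A$-shrub} or a \emph{$B$-shrub}, according to the class of that hub. Its root is the vertex adjacent to the hub. We also count the middle of each link as a $B$-shrub, rooted at any of its vertices in $A$. Let $x_0$ and $y_0$ be the numbers of vertices of $A$ in $A$-shrubs and in $B$-shrubs, respectively. Put
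\begin{gather*}
x=(1+\rho)x_0+\rho k,\qquad y=(1+\rho)y_0+\rho k,\\
z=x+y,\qquad h=z+(1+\rho)|B|+2\rho k.
\end{gather*}
Then
\begin{equation}\label{eq:par}
h\ge2z,\qquad(1+\rho)h\le(1+\varepsilon/2)k,\qquad(1+\rho)z\le t+\varepsilon k/4.
\end{equation}

\section{Places for the hubs}\label{sec:hubs}
For $c\in\LL$ define
$$\sigma(c)=\sum_{u\in N(c)\cap\Sm}\frac1{\dL(u)},\qquad R(c)=\frac{|N(c)\cap\Sm|}{\max\{\sigma(c),1\}}.$$
At most $s\sigma(c)$ vertices of $N(c)\cap\Sm$ have $\dL<s$. Hence
\begin{equation}\label{eq:reach}
|\{u\in N(c)\cap\Sm:\dL(u)\ge s\}|\ge R(c)-s\qquad\text{for all }s\ge0.
\end{equation}

A \emph{plan} is a pair $(\nu,\omega)$ with $0\le\nu\le x$ and $\omega\in\{0,y\}$. We always write $\theta=1-\nu/x$. A vertex $c\in\LL$ is an \emph{$A$-place with margin $\xi$} for this plan if
\begin{enumerate}[({A}1)]
\item $\nu=0$ or $R(c)\ge\omega+\nu+\xi$, and
\item $\nu=x$ or $\dL(c)\ge y+\nu+\theta(h-z)+\xi$.
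\end{enumerate}
A vertex $d$ is a \emph{$B$-place with margin $\xi$} if $\dL(d)\ge y'+\xi$, where $y'=y+\nu$ if $\omega=0$, and $y'=y$ if $\omega=y$.

The intention is to root a fraction $\nu/x$ of the $A$-shrubs in $\Sm$, and all other shrubs in $\LL$. The number $\omega$ records whether the $B$-shrubs have the first claim on $\LL$. Call an ordered edge $(c,d)$ \emph{good} if, for some plan, $c$ is an $A$-place and $d$ is a $B$-place, both with margin $0$.

\begin{lemma}\label{lem:count}
Let $x,y>0$, $z=x+y$ and $h\ge2z$ be any numbers such that all vertices of $\LL$ have degree at least $h$. If there are $g$ good ordered edges for these numbers, then $\sum_{c\in\LL}\deg(c)\le z|V(G)|+2g$.
\end{lemma}
\begin{proof}
The plan $(x,0)$ shows that
\begin{equation}\label{eq:good}
\text{an edge $(c,d)$ with $c\in\LL$, $R(c)\ge x$ and $\dL(d)\ge z$ is good.}
\end{equation}
Put $z_0=y$ if $hy\le z^2$, and $z_0=z$ otherwise. Call a vertex \emph{low} if $\dL<z_0$. Call $c\in\LL$ \emph{poor} if $1+\sigma(c)<\deg(c)/z$.

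We claim that an edge $(c,d)$ is good if $c$ is poor and $d$ is not low. Write $R=R(c)$. Since $\deg(c)\ge2z$, we have $\max\{\sigma(c),1\}\le\deg(c)/z-1$. So if $R\le z$, then
\begin{equation}\label{eq:poor}
\dL(c)\ge\deg(c)-R\Big(\frac{\deg(c)}z-1\Big)\ge R+h\Big(1-\frac Rz\Big).
\end{equation}
Suppose first that $z_0=z$. By \eqref{eq:good} we may assume $R<x$. Then the plan $(R,0)$ works, because $h(1-R/z)\ge y+(1-R/x)(h-z)$. This inequality is linear in $R$ and holds at $R=0$ and at $R=x$.

Suppose next that $hy\le z^2$, or equivalently $(h-z)/x\le h/z$. If $R\ge z$, use the plan $(x,y)$. Otherwise put $R'=\max\{R,y\}$ and use the plan $(R'-y,y)$. The right side of \eqref{eq:poor} decreases in $R$, so $\dL(c)\ge R'+(z-R')(h-z)/x$, which is (A2). The claim follows.

Call a low vertex $u\in\LL$ a \emph{donor} if $R(u)<x$. A donor has more than $\deg(u)-z_0>x$ neighbours in $\Sm$. Therefore
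$$\sigma(u)>\frac{\deg(u)-z_0}x\ge\frac{\deg(u)}z,$$
where the second inequality is equivalent to $y\deg(u)\ge z_0z$, which holds for both choices of $z_0$.

Give every vertex charge $1$. Each vertex of $\Sm$ divides its charge equally among its neighbours in $\LL$, if it has any. Each donor sends $1/z$ to each of its fewer than $z$ neighbours in $\LL$. Then every $c\in\LL$ that is not poor, donors included, ends with at least $\deg(c)/z$.

Let $c$ be poor, and consider the edges $cu$ that are good in neither direction. By the claim $u$ is low. If $u\in\Sm$, it sends $c$ at least $1/z$. If $\dL(c)<z$, the initial charge of $c$ provides $1/z$ for each $u\in\LL$. If $\dL(c)\ge z$, each such $u\in\LL$ is a donor, by \eqref{eq:good} applied to $(u,c)$. So $c$ ends with at least $1/z$ for each of these edges. Summing over $\LL$ proves the lemma.
\end{proof}

\begin{lemma}\label{lem:plan}
There is a plan for which at least $\eta kn$ ordered edges lead from an $A$-place to a $B$-place, both with margin $\zeta k$.
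\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:count} with $x,y,z,h$ multiplied by $1+\rho$. By \eqref{eq:par} and Lemma~\ref{lem:gap}(c), there are at least $\varepsilon kn/8$ good ordered edges. Take one, and divide its plan by $1+\rho$ to obtain $(\bar\nu,\omega)$.

If $\bar\nu=x$, put $\nu=x$. Otherwise let $\nu$ be the largest non-negative multiple of $\zeta k$ that is at most $\bar\nu-\zeta k$, or $0$ if there is none. In both cases (A1) holds with margin $\zeta k$. The scaling gives a margin of at least $\rho y\ge\rho^2k$ in the other two conditions. Passing from $\bar\nu$ to $\nu$ costs at most $2\zeta k(h-z)/x\le4\zeta k/\rho$ of this margin. At most $4/\zeta$ plans arise, so one of them serves at least $\varepsilon\zeta kn/32\ge\eta kn$ edges.
\end{proof}

We fix this plan. From now on, all places have margin $\zeta k$.

\section{The decomposition}\label{sec:dec}
Take six disjoint layers $V_1,\dots,V_6$. The layer $V_3$ is a copy of the set of $A$-places, $V_4$ is a copy of the set of $B$-places, and the others are copies of $V(G)$. Join vertices in consecutive layers whose originals are adjacent in $G$. We shall map $A$ to the odd layers and $B$ to the even layers.

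The \emph{inward} neighbours of a vertex of $V_i$ are those in $V_{i+1}$ if $i\le3$, and those in $V_{i-1}$ if $i\ge4$. Its other neighbours are \emph{outward}. A walk of inward steps reaches $V_3\cup V_4$ within two steps and stays there. A copy is said to lie in a subset of $V(G)$, or to be used, if its original is. All paths and embeddings below must use distinct originals.

\begin{lemma}\label{lem:H}
The layered graph has a non-empty connected subgraph $H$ with the following properties.
\begin{enumerate}[({H}1)]
\item Every vertex has at least $\delta k$ inward neighbours, and every vertex in $\Psi$ has at least $Mk$.
\item $H-\Psi$ has minimum degree at least $\delta k$, and vertices outside $\Psi$ have degree at most $2\Omega k$ in $H$.
\item Every vertex outside $\Psi$ has kept all but at most $\eta k$ of its outward neighbours.
\item If $X\subseteq V(H)\setminus\Psi$, $|X|\le Mk$, and both $X$ and $V(H)\setminus X$ have at least $\delta k/2$ vertices, then at least $\mu k^2$ edges leave $X$.
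\end{enumerate}
\end{lemma}
\begin{proof}
Apply the following operations for as long as possible.
\begin{enumerate}[(1)]
\item Delete a vertex violating (H1), or a vertex of $V_1\cup V_6$ with fewer than $\delta k$ neighbours outside $\Psi$.
\item Delete a vertex violating (H3).
\item If a set $X$ violates (H4) within a component $K$, delete the edges between $X$ and $K\setminus X$.
\end{enumerate}
Any component that remains has the required properties. For (H2) in the four middle layers, use (H3) and Lemma~\ref{lem:gap}(b). It suffices to show that an edge between $V_3$ and $V_4$ survives.

Suppose (3) is applied $j$ times. The $2j$ sets $X$ and $K\setminus X$ form a laminar family, and at most $j$ of them contain a later member. The others are pairwise disjoint, so $j\le12n/(\delta k)$. Count the edges deleted in (3), and the inward edges of the vertices deleted in (1), except for edges from $V_1\cup V_6$ to $\Psi$. Their number is
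$$E\le12\mu kn/\delta+6\delta kn+6Mk|\Psi|\le8\delta kn.$$
Operation (2) deletes at most $E/(\eta k)$ vertices of $V_2\cup V_5$, each with at most $\Omega k$ inward edges. So it deletes at most $(E+\Omega E/\eta)/(\eta k)$ vertices of $V_3\cup V_4$. In total we lose at most $3\Omega^2E/\eta^2<\eta kn$ edges between $V_3$ and $V_4$, and Lemma~\ref{lem:plan} finishes the proof.
\end{proof}

Call $H$ \emph{small} if it has at most $Mk$ vertices, and \emph{large} otherwise. By (H1), a small $H$ has no vertex in $\Psi$.

The \emph{core} of a graph is what remains after repeatedly deleting vertices of degree less than $\gamma k$. A vertex in the core of a subgraph of $H$ has neighbours there with at least $\gamma k/2$ distinct originals.

\begin{lemma}\label{lem:core}
Let $J$ be a graph with all degrees between $\eta\delta k/2$ and $2\Omega k$, and let $|U|\le12k/\eta$. Then the core of $J-U$ misses at most $M_0k/2$ vertices of $J$.
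\end{lemma}
\begin{proof}
Let $D$ be the set deleted from $J-U$. At most $\gamma k|D|$ edges of $J-U$ meet $D$. Summing degrees over $D$ gives $|D|\eta\delta k/2\le2\gamma k|D|+2\Omega k|U|$. Hence $|D|\le8\Omega|U|/(\eta\delta)$.
\end{proof}

For $v\in V(H)\setminus\Psi$, let $N^*(v)$ be its set of outward neighbours. For $v$ in $\Psi$, let $N^*(v)$ be a fixed set of $Mk$ inward neighbours. The \emph{test sets} of $v$ are
$$N^*(v),\qquad N^*(v)\cap\LL,\qquad\{u\in N^*(v)\cap\Sm:\dL(u)\ge s\}\quad(s=0,\dots,2k).$$
Each lies in one layer, so we may view it as a subset of $V(G)$. We now set aside two reservoirs.

\begin{lemma}\label{lem:res}
There are disjoint sets $Q_1,Q_2\subseteq V(G)\setminus\Psi$ such that the following hold for every set $U$ of at most $2\beta k$ vertices of $G$.
\begin{enumerate}[(i)]
\item Every vertex of $H$ has at least $\eta\delta k/2$ inward neighbours in $Q_1\cup\Psi$. Both $H[Q_2]$ and $H-(Q_1\cup Q_2\cup\Psi)$ have minimum degree at least $\eta\delta k/2$.
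\item Every test set $X$ has at least $(1-2\eta)|X|-2k^{2/3}$ vertices outside $Q_1\cup Q_2$.
\item If $H$ is small, any two vertices $u,v$ with distinct originals, whose distance has the parity of $\ell+1$, are joined by a path with exactly $\ell$ inner vertices, all in $Q_1\setminus U$.
\item If $H$ is large, $v\in V(H)$, and $Z$ is a set of at most $M_0k$ vertices of $H$, then there is a path of length between $1$ and $\ell$ from $v$ to a vertex of $H[Q_2]-Z$, with all inner vertices in $(Q_1\cup\Psi)\setminus U$.
\end{enumerate}
\end{lemma}
\begin{proof}
For each $v\in V(H)\setminus\Psi$ we first define sets $X_0\subseteq\dots\subseteq X_j$ outside $\Psi$. If $H$ is large, let $X_0=N_H(v)\setminus\Psi$. If $H$ is small, take the graph formed by the edges meeting $N_H(v)$, repeatedly delete vertices of degree below $\kappa k$, and let $X_0$ be the remaining vertex set. This deletes at most $\kappa Mk^2$ edges, and so at most $\kappa Mk/\delta$ vertices of $N_H(v)$. In both cases $|X_0|\ge\delta k/2$.

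Given $X_i$, let $Y_i$ be the set of vertices outside $X_i\cup\Psi$ with at least $\kappa k$ neighbours in $X_i$. Stop, putting $j=i$, in the following cases:
\begin{enumerate}[(a)]
\item $H$ is small and $|V(H)\setminus X_i|<\delta k/2$;
\item $H$ is large and $|X_i|>Mk/2$;
\item neither holds, and at least $\mu k^2/2$ edges lead from $X_i$ to vertices outside $X_i\cup Y_i$.
\end{enumerate}
Otherwise put $X_{i+1}=X_i\cup Y_i$. By (H4) and (H2), in this case $|Y_i|\ge\mu k/(4\Omega)$. Thus $j\le\ell-4$, and $|X_j|=O(k)$.

Case (c) is impossible for small $H$, since $\kappa M<\mu/2$. In case (c), call the edges in question \emph{exits}, and let $X^*$ be the set of vertices of $X_j$ with at least $\mu k/(4M)$ exits. Then $|X^*|\ge\mu k/(8\Omega)$.

Form a family of the following sets, with their vertices in $\Psi$ removed:
\begin{itemize}
\item all test sets, and the neighbourhoods and inward neighbourhoods of vertices outside $\Psi$;
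\item for each $v$, the set $X_j$ and the non-empty sets $N_H(u)\cap X_i$ with $u\notin\Psi$;
\item in case (c), the set $X^*$ and, for each of its vertices, the other ends of its exits.
\end{itemize}
All these sets have size $O(k)$. By (H2) and $j\le\ell$, each vertex lies in $k^{O(1)}$ of them. Independently put each vertex of $G-\Psi$ into $Q_1$ or into $Q_2$, with probability $\eta$ each. By Azuma's inequality and the local lemma, there is an outcome in which each set $X$ of the family has $\eta|X|\pm k^{2/3}$ vertices in each $Q_i$. This gives (i) and (ii).

A vertex of $X_i\setminus X_{i-1}$ has at least $\eta\kappa k/2$ neighbours in $X_{i-1}$ that lie in $Q_1$. As $\beta\ll\kappa$, we can \emph{descend} from any vertex of $X_j$ to $X_0$ in at most $j$ steps through $Q_1$, avoiding $U$ and any $O(\ell)$ further originals.

For (iii), the vertex $u$ has at least $\delta k/2$ neighbours in $X_j$. Step to one in $Q_1\setminus U$ and descend to $X_0$. Then continue inside $X_0$, which has minimum degree at least $\kappa k$, until $\ell$ vertices have been chosen. By parity the last one lies on the side opposite to $v$, and so belongs to $N_H(v)$.

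For (iv), note that a vertex in $\Psi$ has at least $\eta Mk/2>2M_0k$ neighbours in $Q_2$. This settles the case $v\in\Psi$. In case (b), more than $2M_0k$ vertices of $X_j$ lie in $Q_2$. Choose one outside $Z$ that is not a copy of the original of $v$, and descend from it to $X_0$.

In case (c), at least $\eta^2\mu^2k^2/(128\Omega M)$ exits lead from $Q_1$ to $Q_2\cup\Psi$. At most $13\beta Mk^2$ of them meet $U$ or a copy of the original of $v$, and at most $\kappa M_0k^2$ end in $Z\setminus\Psi$. Take any other one. Descend from its first vertex to $X_0$. If its second vertex lies in $\Psi$, add one more step into $H[Q_2]-Z$.
\end{proof}

\section{Embedding the tree $T$}\label{sec:embed}
We first show how to embed the shrubs once the hubs are placed.

\begin{lemma}\label{lem:shrubs}
Consider any set of shrubs. Assign to each $A$-shrub an \emph{anchor} in $V(H)\cap V_3$ and to each $B$-shrub an anchor in $V(H)\cap V_4$, using at most $|W|+1$ anchors. Let $U_0\subseteq\Psi$ with $|U_0|\le2\beta k$. Then the shrubs can be embedded disjointly in $H'=H-(Q_1\cup Q_2\cup U_0)$, with each root adjacent to its anchor, except that some leaves of $T$ may be omitted. The parent of each omitted leaf (or its anchor, if the leaf is a root) is placed in $\LL$.
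\end{lemma}
\begin{proof}
Put $N'=(1+\rho)N$. Assign the shrubs to $N$ groups uniformly at random. Each shrub has at most $\tau k$ vertices. So by Chebyshev's inequality we can fix an assignment in which each group has at most $x/N'$ vertices of $A$ in $A$-shrubs, at most $y/N'$ vertices of $A$ in $B$-shrubs, and at most $(h-z)/N'$ vertices of $B$. We embed one group per round, one vertex per step.

\medskip\noindent\emph{Weights and prices.}
Each vertex of $G$ outside $Q_1\cup Q_2\cup U_0$ starts with weight $w=1$. All others have weight $0$ and are ignored. Let $q=\lfloor\gamma k/4\rfloor$. In each step we specify a set $O$ of $q$ unused vertices and use one of them, chosen uniformly at random. Its weight becomes $0$, and the other weights in $O$ are multiplied by $q/(q-1)$. Thus the weight of any fixed set is a martingale, and unused vertices have weight at least $1$.

The \emph{load} of an unused vertex $u$ is $1-1/w(u)$. Define its \emph{price} and the \emph{potential} by
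$$p(u)=e^{\lambda(1-1/w(u))}-1,\qquad\Phi=h+\sum_{u\text{ unused}}w(u)p(u).$$
If $u\in O$ is not chosen, its load grows by $1/(qw(u))$. So the expected increase of $\Phi$ in a step is
\begin{equation}\label{eq:drift}
\sum_{u\in O}w(u)(1+p(u))\big(e^{\lambda/(qw(u))}-1\big).
\end{equation}
During a round each load grows by at most $h/(Nq)$, and $1/N\ll\gamma/\lambda$. Hence \eqref{eq:drift} is at most $(1+\eta)\lambda(1+P)$, where $P$ is the largest price in $O$ at the start of the round.

We follow the weights of all test sets of the anchors $c$ and of the vertices in the sets $N^*(c)$. We also follow $\Phi$ minus the sum of the expectations \eqref{eq:drift} so far. These are $k^{O(1)}$ martingales. Stop the process if one of them deviates from its initial value by more than $k^{2/3}$, or if a load exceeds $1-\rho/4$. Until then all weights are at most $4/\rho$, so the differences are bounded by a constant. By Azuma's inequality, with positive probability we never stop for the first reason. We show that in this event all $N$ rounds are completed.

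\medskip\noindent\emph{The available cores.}
Consider the start of a round. Until further notice, prices, weights and $\Phi$ refer to this moment. Put $\Delta=\eta\Phi/k$, and define the \emph{class} of an unused vertex $u$ as $\lfloor p(u)/\Delta\rfloor$. At most $k/\eta$ vertices have positive class. Those of class above $\eta^{-2}$ have total weight at most $\eta k$.

For integers $0\le i,j\le\eta^{-2}$, let $H_{ij}$ be induced in $H'$ by the unused vertices of class at most $i$ in odd layers and of class at most $j$ in even layers. Obtain $H_{ij}^{\LL}$ from it by deleting all edges between an odd-layer vertex in $\Sm$ and an even-layer vertex of positive class. All these graphs contain $H_{00}$.

The graph $H_{00}$ misses at most $12k/\eta$ vertices of $H'$. Apply Lemma~\ref{lem:core} to $H'-\Psi$, and note that each vertex in $\Psi$ has at least $Mk/2$ neighbours in $H'-\Psi$. It follows that the core of $H_{00}$ misses at most $M_0k$ vertices of $H'$. Consequently, each of the graphs $H_{ij}$ and $H_{ij}^{\LL}$ has at most $\gamma M_0k^2$ edges outside its core.

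Consider an edge of $H'$ between unused vertices, with odd end of class $i\le\eta^{-2}$ and even end of class $j\le\eta^{-2}$. Call it \emph{robust} if it lies in the core of $H_{ij}$ and, when its odd end is in $\LL$, also in the core of $H_{ij}^{\LL}$. Otherwise call it \emph{weak}. There are at most $\eta^2k^2$ weak edges. A neighbour of an anchor $c$ is \emph{spoiled} for $c$ if it meets more than $\eta k$ weak edges, or lies in one of our cores that contains fewer than $\gamma k$ neighbours of $c$. At most $3\eta k$ vertices are spoiled for $c$.

Let $c$ be the anchor of a shrub $F$. An \emph{option} for $F$ is a robust edge $uu'$ such that $u$ is an unspoiled neighbour of $c$. Given an option, we can embed $F$ in the corresponding core, starting with its root. A set $O$ of $q$ candidates is always available, because a round uses at most $h/N$ vertices.

Write $a=|F\cap A|$ and $b=|F\cap B|$, and let $p_A$ and $p_B$ be the prices of the odd and even ends of the option. The numbers $P$ for the steps embedding $F$ sum to at most $\Delta|F|$ plus
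\begin{equation}\label{eq:cost1}
ap_A+bp_B.
\end{equation}
If $F$ is an $A$-shrub and the odd end lies in $\LL$, we may instead use the core of $H_{ij}^{\LL}$, and omit every leaf in $B$ whose parent lands in $\LL$. The other leaves in $B$ then go to vertices of class $0$. At most $\min\{a,b\}$ vertices of $F\cap B$ have a child. So \eqref{eq:cost1} can be replaced by
\begin{equation}\label{eq:cost2}
ap_A+\min\{a,b\}p_B.
\end{equation}
We call \eqref{eq:cost1} or \eqref{eq:cost2} the \emph{cost}, and embed each shrub at the least available cost. An anchor in $\Psi$ has at least $\gamma k$ neighbours in the core of $H_{00}$. We embed its shrubs there, at cost $0$.

\medskip\noindent\emph{Cheap options exist.}
For $Y\in\{\LL,\Sm,V\}$, where $V=V(G)$, list the unused vertices of $Y$ by decreasing price. Lay them along $(0,\infty)$ as consecutive intervals of lengths $w(u)$, open on the left. Let $\pi_Y(s)$ be the price at the point $s$, and $0$ beyond the end. Then $\pi_Y$ is non-increasing, and any subset of $Y$ of weight at least $s>0$ contains an unused vertex of price at most $\pi_Y(s)$. Moreover,
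\begin{equation}\label{eq:pi}
\int_0^{s_1}\pi_{\Sm}+\int_0^{s_2}\pi_{\LL}\le\int_0^{s_1+s_2}\pi_V,\qquad\int_0^\infty\pi_V=\Phi-h.
\end{equation}

By Lemma~\ref{lem:res}(ii), every test set $X$ that we follow has weight at least $\min\{|X|,2k\}-6\eta k$. Add the losses from (H3), from classes above $\eta^{-2}$, and from spoiled vertices or weak edges. Altogether, each degree bound in $G$ used below becomes a weight bound that is smaller by at most $20\eta k/\rho\le\zeta k/2$. This includes neighbours $u\in\Psi$ of anchors: here $|N^*(u)|=Mk$, and $N^*(u)\subseteq\LL$ if $u\in V_2$.

So an anchor $c\notin\Psi$ has the following options $uu'$.
\begin{itemize}
\item Let $c\in V_3$ and $0<s<\nu$. By (A1) and \eqref{eq:reach}, at least $\nu-s+\zeta k/2$ neighbours of $c$ in $\Sm$ have $\dL\ge\omega+s+\zeta k/2$. Thus there is an option with $u'\in\LL$, $p(u)\le\pi_{\Sm}(\nu-s)$ and $p(u')\le\pi_{\LL}(\omega+s)$.
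\item Let $c\in V_3$ and $\theta>0$. Vertices of $\LL$ have degree at least $(1+\rho)h$. So by (A2) there is an option with $p(u)\le\pi_{\LL}(y+\nu+\theta(h-z))$ and $p(u')\le\pi_V(h)$.
\item Let $c\in V_4$. In the same way there is an option with $p(u)\le\pi_{\LL}(y')$ and $p(u')\le\pi_V(h)$.
\end{itemize}
Bound the cost of an $A$-shrub by an average: take the first kind of option with density $ds/x$, using \eqref{eq:cost2}, and the second with probability $\theta$. Let $b_1/N'$ and $b_2/N'$ be the numbers of vertices of $B$ in the $A$-shrubs and in the $B$-shrubs of the group. Then $b_1+b_2\le h-z$, and $N'$ times the total cost is at most
\begin{multline*}
\frac{\min\{x,b_1\}}x\int_0^\nu\pi_{\Sm}
+\Big[\int_\omega^{\omega+\nu}\pi_{\LL}+y\pi_{\LL}(y')+\theta b_1\pi_{\LL}\big(y+\nu+\theta(h-z)\big)\Big]\\
+(\theta x+b_2)\pi_V(h).
\end{multline*}
By monotonicity, the first term is at most $\int_0^{(1-\theta)b_1}\pi_{\Sm}$. For either value of $\omega$, the bracket is at most $\int_0^{y+\nu+\theta b_1}\pi_{\LL}$. Since
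$$(1-\theta)b_1+(y+\nu+\theta b_1)+(\theta x+b_2)=z+b_1+b_2\le h,$$
it follows from \eqref{eq:pi} that the total cost is at most $(\Phi-h)/N'$.

\medskip\noindent\emph{The loads stay bounded.}
The round has at most $h/N'$ steps, and $h\Delta\le2\eta\Phi$. So it increases the potential by at most
$$(1+\eta)\lambda\,\frac{h(1+\Delta)+\Phi-h}{N'}+2k^{2/3}\le\Big(1-\frac\rho2\Big)\frac{\lambda\Phi}N.$$
By induction, $\Phi\le he^{\lambda(1-\rho/2)}$ at the start of every round. A vertex of class at most $\eta^{-2}$ then has $1+p\le5\eta^{-1}e^{\lambda(1-\rho/2)}$, and so its load is at most $1-\rho/3$. Only such vertices occur in the sets $O$, and the round adds at most $h/(Nq)<\rho/12$ to a load. Hence no load exceeds $1-\rho/4$, and the process runs to the end.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:add}]
We embed $T$, which contradicts the choice of $G_0$. Outside Lemma~\ref{lem:shrubs}, and until the omitted leaves are added, only hubs and vertices in ends of links will go to $Q_1\cup\Psi$. There are at most $2\beta k$ of them. So by Lemma~\ref{lem:res}(i) we can always extend from a placed vertex by an \emph{inward step} to an unused vertex of $Q_1\cup\Psi$.

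Suppose that $H$ is small, so that it avoids $\Psi$. Embed the forest $T[W]$ by inward steps, with $W\cap A$ in $V_3$ and $W\cap B$ in $V_4$. Anchor the middles of the links at an arbitrary vertex of $V(H)\cap V_4$, and every other shrub at the image of its hub. Apply Lemma~\ref{lem:shrubs}, which does not use $Q_1$. Then join each middle to its two hubs by Lemma~\ref{lem:res}(iii). The parities are right, because $A$ lies in odd layers and $B$ in even layers. Complete the ends of the links by inward steps.

Suppose that $H$ is large. Place one hub in $V_3$ or $V_4$, according to its class, and embed the other hubs and the links moving away from it. A hub adjacent to a placed hub is added by an inward step. Now consider a link whose first hub has been placed at $v$. By Lemma~\ref{lem:core}, the core of the unused part of $H[Q_2]$ misses a set $Z$ of at most $M_0k$ vertices of $H[Q_2]$. Use Lemma~\ref{lem:res}(iv) to embed an initial segment of the path through the link, ending in this core. Add the branches at the inner vertices of that segment by inward steps. Embed the rest of the link, except for its second end, greedily in the core. Finally embed the second end and the next hub by inward steps. As $\ell\ge2$, this hub lands in $V_3\cup V_4$. When all hubs and links are placed, apply Lemma~\ref{lem:shrubs} to the remaining shrubs, anchored at their hubs, with $U_0$ the set of used vertices of $\Psi$.

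In both cases we have embedded all of $T$ except for some leaves whose parents lie in $\LL$. These parents have degree more than $k$ in $G$, so the leaves can be added greedily.
\end{proof}

\section{Concluding remarks}
\begin{itemize}
\item Our results are asymptotic. We have not proved Conjecture~\ref{conj:LKS} or Conjecture~\ref{conj:skew} in exact form, and the question from~\cite{HPS} about avoiding regular pairs is answered only for the approximate statement.
\item Theorem~\ref{thm:main} suggests an exact inequality. Is the total degree of the vertices of degree at least $k$ in a $T$-free graph always at most $(t-1)n$? A positive answer would imply both conjectures. Lemma~\ref{lem:count} has no error term; the losses arise in cleaning the graph and in embedding the tree.
\item The embedding never needs the hubs to have similar neighbourhoods. The bounds on prices hold for all $A$-places and all $B$-places at once, so a long path may end at any place it can reach. This property plays the role of returning to a fixed cluster in the dense proofs.
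\end{itemize}

\end{document}
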